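# One measurement on one boundary patch determines a rough diffusion medium, its obstacles and its sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\rho\,\partial_t^\alpha u-\operatorname{div}(a\nabla u)+B\cdot\nabla u+qu=\sigma(t)f(x)$ on a Lipschitz domain in $\mathbb R^n$, $n\ge2$, with $a$ Lipschitz and $B,q,\rho$ bounded measurable. One input and one flux measurement on an arbitrarily small boundary patch determine the order $\alpha\in(0,2)$ and the domain, including all obstacles. They also determine the coefficients, the initial value and $f$, up to the unavoidable gauge. The main step is a uniqueness theorem for the Calderón problem with local data, unknown obstacles and coefficients of this regularity.

## 1. Results

### 1.1 Setting

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded connected Lipschitz domain, and put
$$\mathcal Au=-\operatorname{div}(a\nabla u)+B\cdot\nabla u+qu,\qquad \mathfrak a(u,v)=\int_\Omega a\nabla u\cdot\nabla v+(B\cdot\nabla u+qu)v .$$
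All coefficients are real, $a$ is Lipschitz, $B,q,\rho\in L^\infty$, and $a,\rho$ have positive lower bounds. For $\alpha\in(0,2)$ and $u_0,f\in L^2(\Omega)$ consider
$$\rho\,\partial_t^\alpha u+\mathcal Au=\sigma(t)f,\qquad u|_{\partial\Omega}=\Phi,\qquad u(0)=u_0,$$
with the Caputo derivative, and with $\partial_tu(0)=0$ if $\alpha>1$.

We compare two such models, indexed by $j=1,2$. Let $\mathcal C$ be an open coordinate cylinder in which $\Omega_1$ is the region above a Lipschitz graph $\Gamma$. Assume that $\Omega_1$ and $\Omega_2$ coincide near $\overline{\mathcal C}$. In the obstacle problem $\Omega_j=\tilde\Omega\setminus\overline{\omega_j}$, and every nonempty open subset of $\partial\tilde\Omega$ contains such a patch $\Gamma$.

Let $H^{1/2}_\Gamma$ be the closure of the set of functions in $H^{1/2}(\partial\Omega_j)$ with compact support in $\Gamma$. Let $H^1_\Gamma$ consist of the $H^1$ functions with trace in $H^{1/2}_\Gamma$. The *flux* is the weak conormal derivative $a\partial_\nu u$, tested on $H^{1/2}_\Gamma$.

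We use the input of [K, KLLY]. Fix $0<t_0<t_1<\cdots$ with finite limit $T$, and set
$$\Phi(t)=\sum_{k\ge1}\psi_k(t)g_k,\qquad \sum_k\|\psi_k\|_\infty\|g_k\|_{H^{1/2}}<\infty .$$
Each $\psi_k\not\equiv0$ is smooth, vanishes for $t\le t_{2k-2}$, and is constant for $t\ge t_{2k-1}$. The $g_k$ are supported in a compact set near which the two domains coincide, and their closed span contains $H^{1/2}_\Gamma$. They may all be supported in $\Gamma$.

The common factor $\sigma\in L^1$ is nonzero and has compact support in $[0,t_0)$. The case of no source is $f=0$.

As in [K], solutions are defined by the Laplace transform. The flux is then a distribution in time supported in $t\ge0$; see §6.

### 1.2 Main theorems

**Theorem 1.** *Suppose the two fluxes on $\Gamma$ agree for $t<T$. Then $\alpha_1=\alpha_2$ and $\Omega_1=\Omega_2$. Moreover, there are positive Lipschitz functions $\kappa,\kappa'$ on $\overline{\Omega_1}$, equal to $1$ on $\Gamma$, such that*
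$$\mathfrak a_2(\kappa u,\kappa'v)=\mathfrak a_1(u,v)\ \ (u,v\in H^1_\Gamma),\qquad \kappa\kappa'\rho_2=\rho_1,\qquad u_0^2=\kappa u_0^1,\qquad \kappa'f_2=f_1. \tag{1}$$
*If two of the coefficients $a,B,q,\rho$, other than the pair $(a,\rho)$, agree on $\Omega_1\cap\Omega_2$, then the two models are identical.*

Conversely, if the orders and domains agree and all $g_k\in H^{1/2}_\Gamma$, then (1) implies equality of the fluxes. So the theorem identifies exactly what the measurement determines.

**Theorem 2.** *Let $q_1,q_2\ge0$. Suppose that for every $g\in H^{1/2}_\Gamma$ the solutions of $\mathcal A_ju=0$, $u|_{\partial\Omega_j}=g$, have the same flux on $\Gamma$. Then $\Omega_1=\Omega_2$ and the first identity in (1) holds, where $\kappa=\kappa'=1$ on $\Gamma$ and*
$$2\nabla\log\kappa=\beta_2-\beta_1,\qquad \beta_j=\frac{B_j-\nabla a_j}{a_j},\qquad \kappa'=\frac{a_1}{a_2\kappa}. \tag{2}$$

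### 1.3 Earlier results and what is new

Kian [K, Theorem 2.1], extending [KLLY], proved simultaneous uniqueness for $B=0$, $q\ge0$, $a\in C^1$ and $C^2$ boundaries, with one of $a,q,\rho$ known. He also assumed that:

1. the input and output sets overlap and together cover the outer boundary;
2. all coefficients already agree in a connected open set that surrounds both obstacles and reaches the output set;
3. $\nabla a$ and $\rho$ satisfy matching conditions at the outer boundary;
4. one of $u_0,f$ is known, or $\sigma$ vanishes near $t=0$;
5. the first input has a sign and compact support in time.

Theorem 1 keeps only the overlap in 1 and removes 2–5. It also lowers the regularity and admits an unknown bounded drift. It contains [K, Theorem 2.3], which treats Hölder drifts with full data, $n\ge3$ and $\alpha\le1$.

The strongest other results I know are the following.

- **Time-dependent or spectral data on one patch.** The boundary control method recovers smooth manifolds ([KKL], [K, Corollary 2.4]). It recovers a bounded potential when $a=\rho=1$ and the domain is known [KMO].
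- **Elliptic data on one patch.** The planar case with more regular coefficients is in [IUY]. Uhlmann and Wang [UW] recover a potential near the patch for $n=3$. A recent preprint of OpenAI [O] gives global uniqueness for $C^\infty$ metrics and conductivities when $n\ge3$.
- **Rough coefficients with full data.** Lipschitz conductivities are treated in [CR] and bounded first-order terms in [KU], without obstacles.
- **An obstacle in an unknown potential.** Liimatainen, Lin and Ola [LLO] treat $n=2$, smooth obstacles and $C^{1,\gamma}$ potentials, with data on the whole outer boundary. The case $n\ge3$ is listed as a long-standing open problem in [L].
- **Sources.** Janno [J] recovers a general source and the initial value for a known operator and irrational order.

Theorem 2 handles rough coefficients, an arbitrary patch and unknown obstacles together, in every dimension $n\ge2$. To my knowledge both theorems are new. For $n\ge3$, Theorem 2 appears to be new even for $a=1$, $B=0$ and no obstacle.

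The plan of the proof of Theorem 2 is due to [O]: continue a mixed Green kernel towards the diagonal, then bound the resulting functionals on shrinking balls by comparing degree-raising and degree-lowering operators. That comparison goes back to tensor tomography; see [PSU]. The argument of [O] uses higher derivatives of the coefficients. Lemma 3, Proposition 4 and §4 give a version that uses no derivatives of the lower-order coefficients. No result of [O] is assumed.

**Remark.** The overlap of input and output cannot be dropped in general. On $\{\frac12<|x|<2\}$ take $a=1$, $B=q=0$, no sources, and radial densities with $\rho_2(r)=r^{-4}\rho_1(1/r)$. Separating variables in $\log r$ gives one-dimensional Schrödinger operators that are reflections of each other. Their end-to-end Dirichlet-to-Neumann coefficients agree, each being the reciprocal of the same Wronskian. So every input on the inner sphere gives the same flux on the outer sphere in both models.

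## 2. A continuation lemma

We write $D(x,r)$ for a ball and $e$ for the last coordinate vector. Consider operators
$$Lu=-\Delta u+b\cdot\nabla u+\operatorname{div}(b'u)+cu$$
with locally bounded coefficients. This class is closed under transposition $L\mapsto L^t$. A *solution* is a weak $H^1_{\rm loc}$ solution of $Lu=0$. Solutions lie in $W^{1,p}_{\rm loc}$ for all $p<\infty$, and in $W^{2,p}_{\rm loc}$ if $b'=0$, with the usual interior estimates.

A *weight* is a smooth real function $\varphi$ with $\nabla\varphi\ne0$ whose Hessian has positive trace on every two-plane containing $\nabla\varphi$. If $\nabla\varphi_0\neq0$ on a compact set, then $e^{\lambda\varphi_0}$ is a weight there for large $\lambda$.

Let $U$ be bounded and open, let $\varphi$ be a weight near $\overline U$, and put $P_\tau=e^{\tau\varphi}\Delta e^{-\tau\varphi}$. Hörmander's estimate [H, §8.3] states that
$$\tau^{3/2}\|v\|+\tau^{1/2}\|\nabla v\|\le C\|P_\tau v\|,\qquad v\in C_c^\infty(U),\ \tau\ge\tau_0. \tag{3}$$
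If $P_\tau v=f+\operatorname{div}g$, apply (3) on a slightly larger set to $v+\chi(\tau^2-\Delta)^{-1}\operatorname{div}g$, with $\chi$ a cutoff. This shows that the right side can be replaced by $C(\|f\|+\tau\|g\|)$. The lower-order terms of $L$ are then absorbed, and
$$\|e^{\tau\varphi}u\|_{H^1}\le C\tau\|e^{\tau\varphi}Lu\|_{H^{-1}(\mathbb R^n)} \tag{4}$$
for $u\in H^1$ compactly supported in $U$. This gives unique continuation from open sets. By Hahn–Banach, for $g\in H^{-1}$ compactly supported in $U$ there is $w$ with
$$L^tw=g\ \text{ in }U,\qquad \|e^{-\tau\varphi}w\|_{H^1(U)}\le C\tau\|e^{-\tau\varphi}g\|_{H^{-1}}. \tag{5}$$

Let $M$ be a second operator of the class. A *separate solution* for $(L,M)$ is a locally bounded function $F(x,y)$ on an open set that solves $L$ in $x$ for each $y$, and $M$ in $y$ for each $x$. By interior estimates it is continuous and locally in $H^1_yH^1_x$. It is locally in $H^1_yH^2_x$ if $L$ has $b'=0$. Separate solutions have unique continuation on connected open sets, by arguing in one variable at a time on products of balls.

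We use the following observation twice.

**(K)** *Let $\mathcal T$ map $H^{-1}$ distributions compactly supported in $U_0$ linearly to $M$-solutions in $V_0$. Suppose $\|\mathcal Tg\|_{L^2}\le C\|g\|_{H^{-1}}$ and $\mathcal TL^t=0$ on $C_c^\infty(U_0)$. Then the kernel of $\mathcal T$ is a separate solution on $U_0\times V_0$.*

Indeed, $g\mapsto\mathcal Tg(y)$ is represented by an $L$-solution $F(\cdot,y)$, with locally uniform bounds. Letting $g\to\delta_x$ shows that $F(x,\cdot)$ is a locally uniform limit of $M$-solutions.

**Lemma 3.** *Let $U,V$ be bounded open sets, with $L,\varphi$ given near $\overline U$ and $M,\psi$ given near $\overline V$, where $\varphi,\psi$ are weights. Let $K\subset U$ and $K'\subset V$ be compact, and put*
$$E=\{(x,y)\in U\times V:\varphi(x)+\psi(y)>0\}.$$
*Then every separate solution $F$ on $E\setminus(K\times K')$ extends to a separate solution on $E$.*

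*Proof.* Fix $\eta>0$. Let $\theta$ be a smooth function of $\varphi+\psi$ that is $0$ below $\eta/2$ and $1$ above $\eta$. Choose $\chi\in C_c^\infty(U)$ and $\chi'\in C_c^\infty(V)$, equal to $1$ on open sets $U'\supset K$ and $V'\supset K'$. For $w\in H^1(U)$ put
$$I_w(y)=\langle[L,\chi](\theta F)(\cdot,y),w\rangle,\qquad y\in V.$$
Here $[L,\chi]$ is a first-order operator with bounded coefficients supported off $K$. We have
$$MI_w=\langle[L,\chi][M,\theta]F,w\rangle,\qquad I_w=\langle\chi\theta F,L^tw\rangle-\langle\chi[L,\theta]F,w\rangle\quad\text{on }V\setminus K'. \tag{6}$$
The commutators with $\theta$ are supported where $\varphi+\psi\le\eta$. If $L^tw=0$, then (4) applied to $\chi'I_w$ gives
$$\|e^{\tau\psi}\chi'I_w\|_{L^2}\le C\tau^2e^{\tau\eta}\|e^{-\tau\varphi}w\|_{L^2}. \tag{7}$$

Take balls $U_0\Subset U'$ and $V_0\Subset V'$ with $A+\inf_{V_0}\psi>\eta$, where $A=\inf_{U_0}\varphi$. Let $g\in H^{-1}$ be compactly supported in $U_0$. By (5), for large integers $k$ there are $w_k$ with
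$$L^tw_k=g,\qquad \|e^{-k\varphi}w_k\|_{L^2}\le Ck^2e^{-kA}\|g\|_{H^{-1}} .$$
By (7), $I_{w_{k+1}-w_k}$ is exponentially small in $L^2(V_0)$. Hence $\mathcal Tg=\lim I_{w_k}$ exists and is bounded by $C\|g\|_{H^{-1}}$. Again by (7), the limit is the same for every sequence with $L^tw_k=g$ and $\|e^{-k\varphi}w_k\|=O(k^2e^{-kA})$. So $\mathcal T$ is linear and compatible with shrinking the balls.

The first formula in (6) gives $M\mathcal Tg=0$. If $g=L^tv$ with $v\in C_c^\infty(U_0)$, we may take $w_k=v$, so $\mathcal Tg=0$. By (K) we obtain a separate solution $F^*$ on $(U'\times V')\cap\{\varphi+\psi>\eta\}$. The second formula in (6) gives $F^*=F$ where $y\notin K'$.

Since $\psi$ has no local maximum, every component of a set $\{y\in V':\psi(y)>c\}$ meets $V'\setminus K'$. By unique continuation in $y$, the function $F^*$ is determined by its values for $y\notin K'$, and it equals $F$ where $x\notin K$. The extensions are therefore consistent as $\eta\to0$ and $U',V'$ exhaust $U,V$. ∎

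## 3. Functionals on moving balls

Let $\ell$ be a smooth function on $D(e,1)$ satisfying
$$0<\ell\le C,\qquad |\partial^\beta\ell|\le C_\beta\,\ell^{1-|\beta|},\qquad \log\ell\ \text{concave}. \tag{8}$$
For small $\varepsilon>0$ put
$$r(y)=\varepsilon\,\ell(y)^3e^{-|y|^2},\qquad h=-\log r,\qquad V=D(e,\tfrac14).$$
Then $\nabla^2h\ge2I$, and $|\partial^\beta h|\le C_\beta\ell^{-|\beta|}$ for $\beta\ne0$. Constants in this section depend only on $n$ and the constants in (8). In particular they do not depend on $\inf\ell$.

Let $m$ be a linear functional on harmonic polynomials. At a point $y$, let $|m|$ and $|m|_-$ be its norms dual to
$$\Big(r^{-n}\!\int_{D(y,r)}|p|^2\Big)^{1/2}\quad\text{and}\quad\Big(r^{-n}\!\int_{D(y,r)}|p|^2+r^2|\nabla p|^2\Big)^{1/2},\qquad r=r(y).$$
Thus $|m|_-\le|m|$. A family $m(y)$ is differentiated weakly, on each fixed polynomial.

**Proposition 4.** *Let $\varepsilon$ be sufficiently small. Suppose $m,f,g_1,\dots,g_n$ are families of functionals with compact support in $V$ and $\Delta m=f+\operatorname{div}g$. Then*
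$$\int|m|^2+r^2|\nabla m|_-^2\,dy\le C\int|g|^2+r^2|f|_-^2\,dy,$$
*provided both sides are finite.*

*Proof.* **Step 1: coordinates.** Give $Z=\{\xi+i\xi':\xi,\xi'\in\mathbb R^n\text{ orthonormal}\}$ its $O(n)$-invariant probability measure. Let $\mathcal H_k\subset L^2(Z)$ consist of the restrictions of homogeneous polynomials of degree $k$. Since $\zeta\cdot\zeta=0$ on $Z$, these are the restrictions of the harmonic ones. They form an irreducible representation of dimension $d_k\asymp K^{n-2}$, where $K=k+1$.

Put $p_\zeta(x)=(\zeta\cdot(x-y))^k$ and
$$\gamma_k=k+\tfrac{3n}4-1,\qquad W_k=kh+|y|^2,\qquad v_k(y,\zeta)=\frac{\gamma_0\cdots\gamma_{k-1}}{k!}\,e^{W_k}\,m(p_\zeta).$$
Let $M_k$ be the norm of $m$ on harmonic polynomials homogeneous of degree $k$ in $x-y$, normed by their root mean square on $\partial D(y,r)$. The mean of $|p_\zeta|^2$ on that sphere is $r^{2k}k!/(n/2)_k\asymp r^{2k}K^{1-n/2}$. Schur's lemma gives
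$$\int_Z|m(p_\zeta)|^2\asymp M_k^2\,r^{2k}K^{1-n/2}/d_k .$$
Hence $\|v_k\|^2\asymp M_k^2/K$. On the other hand $|m|^2\asymp\sum KM_k^2$ and $|m|_-^2\asymp\sum M_k^2/K$. So in $\bigoplus\mathcal H_k$,
$$|m|\asymp\|Kv\|,\qquad |m|_-\asymp\|v\|. \tag{9}$$

In these coordinates $\partial_j$ and $\Delta$ become
$$(D_jv)_k=(\partial_j-\partial_jW_k)v_k+\gamma_{k-1}r^{-1}\zeta_jv_{k-1},$$
$$(Pv)_k=(\nabla-\nabla W_k)^2v_k+2\gamma_{k-1}r^{-1}A_{k-1}v_{k-1},\qquad A_k=\zeta\cdot(\nabla-\nabla W_k),$$
with $v_{-1}=0$. In Steps 2–4 we prove that
$$\|K^{3/2}v\|+\|K^{1/2}\ell\,\nabla v\|\le C\|rPv\| \tag{10}$$
for finite sequences $v_k\in C_c^\infty(D(e,\frac12);\mathcal H_k)$. Here the norms include integration in $y$.

**Step 2: an angular estimate.** Let $k\ge1$, and let $\Pi$ be the orthogonal projection of $L^2(Z)$ onto $\mathcal H_{k-1}$. We claim that for $p\in\mathcal H_k$ and real $\xi$,
$$K\|(1-\Pi)(\bar\zeta\cdot\xi)p\|^2+\|(\zeta\cdot\xi)p\|^2\asymp|\xi|^2\|p\|^2. \tag{11}$$

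Take $\xi=e_1$, $\|p\|=1$ and $p$ harmonic. In the Fischer product $\langle z^\beta,z^{\beta'}\rangle_F=\beta!\,\delta_{\beta\beta'}$, multiplication by $z_j$ is adjoint to $\partial_j$. Schur's lemma gives $\|p\|^2=N_k\|p\|_F^2$ with $N_k=2^k/(k!\,d_k)$. Put
$$\lambda_k=N_k/N_{k-1}=2/k+O(k^{-2}),\qquad s=\|\partial_1p\|_F^2/\|p\|_F^2 .$$
The harmonic part of $z_1p$ is $z_1p-(z\cdot z)\,\partial_1p/(2k+n-2)$, and $\Pi\bar\zeta_1p=\lambda_k\partial_1p$. Therefore
$$\|\zeta_1p\|^2=\lambda_{k+1}\Big(1+s-\frac{2s}{2k+n-2}\Big),\qquad \|\Pi\bar\zeta_1p\|^2=\lambda_ks\le\|\zeta_1p\|^2\le1 .$$
Subtracting gives
$$\|(1-\Pi)\bar\zeta_1p\|^2=\lambda_{k+1}+O(s/k^2)=\lambda_{k+1}+O(\|\zeta_1p\|^2/k),$$
which proves (11).

**Step 3: the positive commutator.** Put $u=v/r$ and write $rPr=Y+X$. Here $Y_k=r(\nabla-\nabla W_k)^2r$ preserves the degree, and $X_k=2\gamma_kA_kr$ raises it by one.

The scalar adjoint $A_k^*=-\bar\zeta\cdot(\nabla+\nabla W_k)$ satisfies $rA_{k-1}^*r^{-1}=A_k^*$. Hence $\|Xu\|^2-\|X^*u\|^2=4\sum Q_k$, where
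$$Q_k=\gamma_k^2\|A_kv_k\|^2-\gamma_{k-1}^2\|\Pi A_k^*v_k\|^2$$
and the last term is absent for $k=0$. We have $[A_k^*,A_k]=2\nabla^2W_k(\zeta,\bar\zeta)\ge8K$. So for $k\ge1$,
$$Q_k\ge(\gamma_k^2-\gamma_{k-1}^2)\|A_kv_k\|^2+\gamma_{k-1}^2\|(1-\Pi)A_k^*v_k\|^2+8K\gamma_{k-1}^2\|v_k\|^2 .$$

There are real vector fields $\xi_1,\xi_2=O(K)$ with
$$\ell A_kv_k=\zeta\cdot\nabla(\ell v_k)+(\zeta\cdot\xi_1)v_k,\qquad \ell A_k^*v_k=-\bar\zeta\cdot\nabla(\ell v_k)+(\bar\zeta\cdot\xi_2)v_k .$$
Apply the lower bound in (11) to the Fourier transform of $\ell v_k$, and the upper bound to the terms containing $\xi_1,\xi_2$. This gives $K\|\nabla(\ell v_k)\|^2\le C(Q_k+K^3\|v_k\|^2)$. Hence
$$Q_k\ge c\big(K^3\|v_k\|^2+K\|\ell\nabla v_k\|^2\big). \tag{12}$$
For $k=0$, $v_0$ is independent of $\zeta$ and $Q_0=c\|(\nabla-2y)v_0\|^2$. So (12) holds in that case too.

**Step 4: the remaining commutators.** We have
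$$\|rPv\|^2\ge\|(X+Y)u\|^2-\|(X+Y)^*u\|^2=4\sum Q_k+\langle[Y^*,Y]u,u\rangle+2\operatorname{Re}\langle(Y^*X-XY^*)u,u\rangle .$$

Say that a finite sum of terms $c(y,\zeta)k^j\partial^\beta$ has *type* $(w,d)$ if $|\partial_y^{\beta'} c|\le C_{\beta'}w\,\ell^{|\beta|-d-|\beta'|}$ for all $\beta'$. Its *degree* is $\max(j+|\beta|)$. Under composition the factors $w$ multiply and the numbers $d$ add. Type and degree are preserved by adjoints and by $k\mapsto k+1$. The top-degree part of a composition is the commutative product of the top-degree parts.

Now $Y_k$ has type $(r^2,2)$ and degree $2$, while $A_kr$ has type $(r,1)$ and degree $1$. It follows that:

- $r^{-1}(Y_{k+1}^*A_kr-A_krY_k^*)r^{-1}$ has type $(r,3)$ and degree at most $2$.
- $r^{-1}[Y_k^*,Y_k]r^{-1}$ has type $(r^2,4)$ and degree at most $3$. Its differential order is at most $2$, because $Y_k^*-Y_k$ has order one.

Include the factor $2\gamma_k$ in the first operator and use $r\le\varepsilon\ell^3$. Every resulting term $ck^j\partial^\beta$ then satisfies
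$$|\beta|\le2,\qquad j+|\beta|\le3,\qquad |c|+\ell|\nabla c|\le C\varepsilon\ell^{|\beta|}.$$
After one integration by parts in the second-order terms, the last two inner products are bounded by
$$C\varepsilon\big(\|K^{3/2}v\|^2+\|K^{1/2}\ell\nabla v\|^2\big).$$
With (12), this proves (10) for small $\varepsilon$.

**Step 5: conclusion.** Estimate (10) extends to compactly supported $v$ with $Kv,\nabla v,Pv\in L^2$. Indeed, each $v_k$ is then in $H^2$. Multiply by a smooth cutoff $\theta(k/N)$. Its commutator with $rP$ is bounded by the tail $k\asymp N$ of $\|\nabla v\|+\|Kv/\ell\|$, which tends to zero.

Write $f,g$ in the same coordinates, so that $Pv=f+\sum D_jg_j$. Solve $(-\Delta+K^2r^{-2})w_k=\operatorname{div}g_k$ in $H^1_0(D(e,\frac12);\mathcal H_k)$. Then
$$\|\nabla w_k\|+\|Kw_k/r\|\le C\|g_k\|.$$
Take $\chi\in C_c^\infty(D(e,\frac12))$ equal to $1$ on $V$. We have $D_j=\partial_j+O(K/r)$ and $P=\Delta+O(K/r)\nabla+O(K^2/r^2)$. The term $\operatorname{div}g$ therefore cancels in $P(v+\chi w)$, and
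$$\|rP(v+\chi w)\|\le C(\|rf\|+\|Kg\|).$$
By (10), $\|Kv\|+\|r\nabla v\|\le C(\|rf\|+\|Kg\|)$. The proposition follows from (9). ∎

We next recover a solution near a sphere from its moments. Put
$$D=D(e,\tfrac12),\qquad \mathcal S=D\setminus\overline D(e,\tfrac25),\qquad \mathcal R_y=\{r(y)<|x-y|<3r(y)\}.$$
For $y\in V$ and harmonic polynomials $p$ define
$$m^0[u](p)=\int_{\partial D(y,r)}(u\,\partial_\nu p-p\,\partial_\nu u),$$
where $\nu$ points out of the ball.

**Lemma 5.** *Let $L=-\Delta+b\cdot\nabla+c$ with $b,c$ sufficiently small in $L^\infty(D)$. If $u\in H^2(D\setminus\overline D(y,r))$ solves $Lu=0$, then*
$$r^{n/2-1}\|u\|_{H^1(\mathcal R_y)}\le C\big(|m^0[u]|_-+\|u\|_{H^1(\mathcal S)}\big),$$
$$r^{n/2}\|\nabla^2u\|_{L^2(\mathcal R_y)}\le C\big(|m^0[u]|+\|u\|_{H^1(\mathcal S)}\big).$$

*Proof.* Extend $u$ harmonically into the ball to get $\bar u\in H^1(D)$. Then
$$-\Delta\bar u=\mu_0-1_{\{|x-y|>r\}}(b\cdot\nabla u+cu),$$
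where $\mu_0$ is the density on the sphere that represents $m^0[u]$. Transported to the unit sphere, $\mu_0$ has $H^{-1/2}$ and $H^{1/2}$ norms comparable to $|m^0[u]|_-$ and $|m^0[u]|$.

Let $N$ be the Newton potential of $\mu_0$, and put $\Lambda=r^{1-n/2}|m^0[u]|_-$. The single-layer estimates on the unit sphere give
$$\|\nabla N\|_{L^2(\mathcal R_y)}\le C\Lambda,\qquad \|\nabla^2N\|_{L^2(\mathcal R_y)}\le Cr^{-n/2}|m^0[u]| .$$
By the Hölder and Sobolev inequalities,
$$\|\phi\|_{L^2(D(y,3r))}\le Cr^{1/2}\|\phi\|_{H^1(D(e,2/5))}. \tag{13}$$
Hence $\|\mu_0\|_{H^{-1}}\le Cr^{-1/2}\Lambda$. The energy estimate with a cutoff, the smallness of $b,c$, and interior regularity give
$$\|\bar u\|_{H^1(D)}+\|N\|_{H^1(D)}+\|\bar u-N\|_{H^2(D(e,2/5))}\le C\big(r^{-1/2}\Lambda+\|u\|_{H^1(\mathcal S)}\big).$$
Apply (13) to $\bar u$ and to $\nabla(\bar u-N)$. Together with the bounds for $N$, this proves both estimates. ∎

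## 4. Local uniqueness

A *Green kernel* for $L$ is a separate solution $G$ for $(L,L^t)$ off the diagonal with two further properties. First, for each $\gamma>0$, locally,
$$|G(x,y)|\le C_\gamma|x-y|^{2-n-\gamma}. \tag{14}$$
Second, if a cutoff $\chi$ equals $1$ near $y$ and $L^tv=0$ near its support, then
$$v(y)=-\langle[L,\chi]G(\cdot,y),v\rangle. \tag{15}$$

**Proposition 6.** *Let $L_j=-\Delta+b_j\cdot\nabla$ have real bounded coefficients and Green kernels $G_j$ in $D(0,3)$. Put $O=D(-e,1)$. If $b_1=b_2$ in $O$ and $G_1=G_2$ on $O\times O$, then $b_1=b_2$ near $0$.*

*Proof.* For $x\ne y$ define
$$F(x,y)=G_1(x,y)\ \text{ if }y\in O,\qquad F(x,y)=G_2(x,y)\ \text{ if }x\in O.$$
This is a separate solution for $(L_1,L_2^t)$.

**Step 1: a first extension.** Let $\Sigma=\{|x|=\frac12\}$ and
$$K=\{\tfrac14\le|x|\le\tfrac34\}\setminus O,\qquad K'=\overline D(0,\tfrac18)\setminus O.$$
Let $U\subset\{\frac15<|x|<1\}$ be a neighbourhood of $K$ whose closure misses the negative $x_n$-axis. Put
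$$\varphi_0=\frac{x_1}{|x|+x_n}+C_0-C_0'\big(|x|-\tfrac12\big)^2 .$$
The first term is a stereographic coordinate, so $\nabla\varphi_0\ne0$. Choose $C_0$ and then $C_0'$ so that $\varphi_0>0$ on $U\cap\Sigma$ and $\varphi_0<0$ on $U\setminus(O\cup K)$.

On $D(0,\frac15)$ put $\psi_0=\frac12-|y+e/2|$. It vanishes at $0$ and is negative elsewhere outside $O$. Take the weights
$$\varphi=e^{\lambda\varphi_0}-1,\qquad \psi=\lambda'(e^{\lambda\psi_0}-1).$$
For large $\lambda'$, the conditions $x,y\notin O$ and $\varphi+\psi>0$ force $(x,y)\in K\times K'$. Lemma 3 therefore extends $F$ to a neighbourhood of $\Sigma\times\{0\}$. Interchanging the variables extends it to a disjoint neighbourhood of $\{0\}\times\Sigma$.

**Step 2: inversion.** For small $s>0$ use the coordinates
$$X=\frac{s(x+se)}{|x+se|^2},\qquad x=-se+\frac{sX}{|X|^2}.$$
Apply the Kelvin transform in both variables: multiply solutions by $J^{(n-2)/2}$ and equations by $J^{(n+2)/2}$, where $J=s/|X|^2$. This preserves transposition and (14)–(15). We keep the notation $F,G_j,L_j$. Now
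$$L_j=-\Delta+b_j\cdot\nabla+c_j,\qquad |b_j|+|c_j|\le Cs\ \text{ on }D(e,\tfrac34). \tag{16}$$

The point $0$ becomes $e$, and $\{|X|>1\}$ corresponds to a subset of $O$. The image of $\Sigma$ lies in $\{|X|\le3s\}$. For some $C_1$ independent of $s$, the set $\{|Y|>C_1s\}$ corresponds to a subset of the neighbourhoods of $0$ found in Step 1.

Let $K=K'$ now be the closed region between the image of $\Sigma$ and the unit sphere. On a thin neighbourhood of it use the weights
$$\omega\cdot X+s|X|^2,\qquad -\omega\cdot Y+s|Y|^2-R,\qquad R=(C_1+12)s,\quad |\omega|=1.$$
Where their sum is positive, $|X-Y|>(C_1+4)s$. At such a point outside $K\times K$, either one variable has modulus greater than $1$, or one is close to the image of $\Sigma$ and the other has modulus greater than $C_1s$. In both cases $F$ is already defined.

Put $H=\{X_n>\frac14\}$. By Lemma 3, $F$ extends to each convex set $\{X,Y\in H:\omega\cdot(X-Y)>R\}$. A nonempty intersection of two such sets contains points with $|Y|>1$, as we see by translating both variables along $e$. So the extensions agree.

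Rename the variables $x,y$. We have a separate solution $F$ on $(H\times H)\setminus S_0$, where
$$S_0=\{x=y\}\cup\{|x|\le1,\ |y|\le1,\ |x-y|\le R\},$$
and $F=G_1$ for $|y|>1$.

**Step 3: shrinking the singular set.** For $0<\eta\le1$ put
$$\ell_\eta(y)=\eta\,\Theta\Big(\frac{1-y_n-2^{-8}}{\eta}\Big),\qquad \Theta(t)=\log(1+e^t).$$
We have $\Theta\Theta''\le\Theta'^2$, $\Theta-t\Theta'>0$, and $|\Theta^{(j)}|\le C_j\Theta^{1-j}$. So (8) holds uniformly in $\eta$, and $\ell_\eta$ increases strictly with $\eta$. Let $r=r_\eta$ be the corresponding radius.

If $|y|\le1$ and $|y-e|\ge\frac18$, then $1-y_n\ge2^{-7}$, so $\ell_\eta\ge2^{-8}$. Fix $\varepsilon$ small, and then $s$ small. We may then assume that, on $\overline V$,
$$r_1>R,\qquad\text{and}\qquad r_\eta(y)>2R\ \text{ whenever }|y|\le1,\ |y-e|\ge\tfrac18. \tag{17}$$

Let $S_\eta=S_0\cap\{|x-y|\le r_\eta(y)\}$. We claim that $F$ extends to $(H\times V)\setminus S_\eta$ for every $\eta$.

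The $x$-sections of $S_\eta$ are convex and contain $y$. Moving $x$ radially away from $y$ therefore joins every point outside $S_\eta$ to the complement of $S_0$, without meeting $S_\eta$. So the extension is unique when it exists. The claim holds for $\eta=1$ by (17), and it passes to positive limits of decreasing sequences. It remains to pass from $\eta$ to a smaller value.

The contact set $S_0\cap\{|x-y|=r_\eta(y)\}$ is compact in $H\times V$, by (17). Let $(x_*,y_*)$ belong to it, and put $d(x,y)=|x-y|-r(y)$. At this point write
$$\theta=\frac{x_*-y_*}{r},\qquad p=\nabla r,\qquad \lambda=p\cdot\theta,$$
and let a prime denote projection onto $\theta^\perp$. A vector $(\xi,\upsilon)$ is tangent to $\{d=0\}$ when $\theta\cdot\xi=(\theta+p)\cdot\upsilon$. Call this common value $t$. We have
$$r\,\nabla^2d(\xi,\upsilon)=|\xi'-\upsilon'|^2-r\nabla^2r(\upsilon,\upsilon).$$

Add the inequalities $\frac12|z|^2\ge z\cdot A-\frac12|A|^2$ for $z=\xi'-\upsilon'$ and the two choices $A=\lambda\xi'-tp'$ and $A=\lambda\upsilon'-tp'$. On tangent vectors this gives $r\nabla^2d\ge Q_1(\xi)+Q_2(\upsilon)$, where
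$$Q_1=\lambda|\xi'|^2-2t\,p'\cdot\xi'-\tfrac12|\lambda\xi'-tp'|^2+\nu t^2,\qquad t=\theta\cdot\xi,$$
$$Q_2=-\lambda|\upsilon'|^2+2t\,p'\cdot\upsilon'-\tfrac12|\lambda\upsilon'-tp'|^2-\nu t^2-r\nabla^2r(\upsilon,\upsilon),\qquad t=(\theta+p)\cdot\upsilon .$$
The constant $\nu$ is free. Choose $\nu=\frac12|p|^2-\lambda+r^2$. Then $Q_1$ has trace $r^2$ on every two-plane containing $\theta$.

Consider a two-plane containing $\theta+p$, and omit the last term of $Q_2$ for the moment. Up to $O(|p|^3)$, the unit vector orthogonal to $\theta+p$ contributes $-\lambda-\frac12\lambda^2$ to the trace. The unit vector along $\theta+p$ contributes
$$\tfrac32|p'|^2-\tfrac12|p|^2+\lambda+2\lambda^2-r^2|\theta+p|^2 .$$
The sum is $|p|^2-r^2|\theta+p|^2+O(|p|^3)$. The omitted term is $-r\nabla^2r=r^2\nabla^2h-p\otimes p$, with trace at least $4r^2-|p|^2$. Since $|p|^3\le C\varepsilon r^2$, the trace of $Q_2$ is positive.

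For small $\delta>0$ the functions
$$\varphi(x_*+\xi)=\theta\cdot\xi+\frac{Q_1(\xi)}{2r}-\delta|\xi|^2,\qquad \psi(y_*+\upsilon)=-(\theta+p)\cdot\upsilon+\frac{Q_2(\upsilon)}{2r}-\delta|\upsilon|^2$$
are therefore weights on small balls. By Taylor's formula,
$$\varphi+\psi\le d+Cd^2-c(|\xi|^2+|\upsilon|^2).$$
Apply Lemma 3 to $\varphi+\delta'$ and $\psi$, with $K,K'$ the closed balls of half the radius and $\delta'>0$ small. We obtain an extension of $F$ near $(x_*,y_*)$. It agrees with $F$ on the side $d>0$, by unique continuation along the segment $(x_*+t\theta,y_*)$, $t>0$, on which $\varphi$ increases.

Restrict each local extension to a neighbourhood in which $(y,(x-y)/|x-y|)$ ranges over an open set and $|d|$ is less than a constant. Moving $x$ radially into $\{d>0\}$ shows that these extensions agree with each other, and with $F$ off $S_\eta$. By compactness they cover $S_\eta\setminus S_{\eta'}$ for some $\eta'<\eta$. This proves the claim.

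In particular, for each $\eta$, $F$ is a separate solution on a neighbourhood of $\{|x-y|\ge r_\eta(y)\}$ in $H\times V$.

**Step 4: a uniform estimate.** Fix $\eta$. With all norms taken in $x$, put
$$\mathcal N(y)=r^{n/2}\Big(r^{-1}\|F\|_{H^1(\mathcal R_y)}+\|\nabla_x^2F\|_{L^2(\mathcal R_y)}+\|\nabla_yF\|_{H^1(\mathcal R_y)}\Big),$$
$$\mathcal N_0(y)=\|F\|_{H^1(\mathcal S)}+\|\nabla_yF\|_{H^1(\mathcal S)}.$$
Both are in $L^2_{\rm loc}(V)$, and $\mathcal N_0$ is independent of $\eta$. Let $V_1,V_2,V_3$ be the balls about $e$ of radii $\frac18,\frac16,\frac15$. Up to and including (22), constants are independent of $s$ and $\eta$.

Fix a linear extension operator from $\{1<|z|<3\}$ to $\{|z|<3\}$ that preserves constants and is bounded on $L^2$, $H^1$ and $H^2$. Apply it in the variable $z=(x-y)/r(y)$ to extend $F|_{\{|x-y|>r\}}$ to a function $\tilde F$. The extension commutes with differentiation in $y$ at fixed $z$, that is, with
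$$\partial_{y_j}+\partial_{x_j}+(\partial_jr)\,z\cdot\nabla_x.$$
Hence the expression defining $\mathcal N$, computed for $\tilde F$ on all of $D(y,3r)$, is at most $C\mathcal N$.

Put $w=b_1\cdot\nabla_x\tilde F+c_1\tilde F$ and $\mu=-\Delta_x\tilde F+w$. Then $\mu$ is supported in $\{|x-y|\le r\}$, and
$$r^{n/2}\|\mu\|_{L^2}\le C\mathcal N,\qquad r^{n/2}\big\|\,|\nabla_yw|+|w|/r\,\big\|_{L^2(D(y,3r))}\le Cs\,\mathcal N. \tag{18}$$

Choose $\chi_0\in C_c^\infty(D)$ equal to $1$ on $D(e,\frac25)$. For harmonic polynomials $p$ define
$$m(y)(p)=\int\mu p\,dx=-\int_{\mathcal S}F\,\Delta(\chi_0p)\,dx+\int\chi_0wp\,dx. \tag{19}$$
Thus $|m|\le C\mathcal N$. Green's formula, applied to (19) and to its $y$-derivatives, gives
$$m(p)=m^0[F](p)+\int_{D(y,r)}wp,\qquad \partial_jm(p)=m^0[\partial_{y_j}F](p)+\int_{D(y,r)}(\partial_{y_j}w)p .$$
Apply Lemma 5 to $F$ and $\partial_{y_j}F$, and absorb the terms bounded in (18). For small $s$ we get
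$$\mathcal N\le C\big(|m|+r|\nabla m|_-+\mathcal N_0\big). \tag{20}$$

Next we find an equation for $m$. Let $M=L_2^t$, acting in $y$. For almost every $x$, $Mw(x,\cdot)=0$ outside the section $\{y:|x-y|\le r(y)\}$. For fixed $x$ near $V_2$, $z=(x-y)/r(y)$ is a coordinate on $\{|z|\le3\}$. It is uniformly bi-Lipschitz at scale $r(x)\asymp r(y)$, because $|\nabla r|\le C\varepsilon$.

Given $\Psi\in C_c^\infty(D\times V_2)$, keep its values for $|z|\le1$, reflect them across $|z|=1$ at fixed $x$, and cut off to $|z|<2$. This does not change $\langle Mw,\Psi\rangle$. Hence, by (18),
$$|\langle Mw,\Psi\rangle|\le Cs\|\mathcal N\|_{L^2(V_3)}\,\big\|r^{-n/2}(|\nabla_y\Psi|+|\Psi|/r)\big\|_{L^2(|x-y|\le r)} .$$
By the Riesz theorem, $Mw=\operatorname{div}_yg+g_0/r$ on $D\times V_2$. Here $g,g_0$ are supported in $\{|x-y|\le r\}$, and $\|r^{n/2}(g,g_0)\|_{L^2}\le Cs\|\mathcal N\|_{L^2(V_3)}$.

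Regard $g,g_0$ as functionals by integrating in $x$. The integral over $\mathcal S$ in (19) is annihilated by $M$. So on $V_2$,
$$-\Delta m=\operatorname{div}(g+b_2m)+g_0/r-c_2m,\qquad \int_{V_2}|g|^2+|g_0|^2\le Cs^2\int_{V_3}\mathcal N^2. \tag{21}$$

Take $\chi\in C_c^\infty(V_2)$ equal to $1$ on $V_1$. Apply Proposition 4 to
$$\Delta(\chi m)=\chi\Delta m+2\operatorname{div}(m\nabla\chi)-m\Delta\chi .$$
Using (16), (20), (21) and $|m|\le C\mathcal N$, we obtain
$$\int_{V_1}\mathcal N^2\le Cs^2\int_{V_3}\mathcal N^2+C\int_{V_3\setminus V_1}\mathcal N^2+C\int_{V_1}\mathcal N_0^2. \tag{22}$$
Fix $s$ so that $Cs^2<\frac12$. From now on constants may depend on $s$.

It remains to bound the integral over $V_3\setminus V_1$. Where $|y|\le1$ we have $r>2R$ by (17), so this part is bounded independently of $\eta$, by Step 2. Where $|y|>1$ we have $F=G_1$. By (14) and scaled interior estimates, the mean of $\mathcal N^2$, computed for $G_1$, over a ball of radius $r/10$ is at most $C_\gamma r^{-2\gamma}$. Finally $r_\eta\ge e^{-C/\eta}$ on $V$. As $\gamma>0$ is arbitrary,
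$$\|\mathcal N\|_{L^2(V_1)}\le C_\delta\,e^{\delta/\eta}\qquad\text{for every }\delta>0. \tag{23}$$

**Step 5: conclusion.** For an $L_1^t$-solution $v$ in $D(e,\frac34)$ put
$$\mathcal Tv(y)=-\langle[L_1,\chi_0]F(\cdot,y),v\rangle=\int\mu(x,y)v(x)\,dx .$$
The first expression shows that $\mathcal Tv$ is independent of $\eta$ and solves $L_2^t$ in $V$. By (15), it equals $v$ where $|y|>1$.

The second expression, (18) and the Hölder continuity of $v$ give
$$|\mathcal Tv(y)-v(y)\,m(y)(1)|\le C_v\,r^{1/2}\mathcal N(y).$$
On $D(e,2^{-9})$ we have $r_\eta\le e^{-c/\eta}$. Let $\eta\to0$ and use (23). For any two solutions $v,v_0$ we find
$$v_0\,\mathcal Tv=v\,\mathcal Tv_0\quad\text{near }e. \tag{24}$$

Fix an exponent $p>n$. By (16) and perturbation of the Dirichlet problem on $D(e,\frac34)$, there is an $L_1^t$-solution $v_0=1+O(s)$ in $W^{1,p}$. Likewise there are $w_i=x_i+O(s)$ in $W^{2,p}$ solving
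$$\Delta w_i+(2\nabla\log v_0+b_1)\cdot\nabla w_i=0.$$
We may assume $s$ was fixed so small that $v_0>0$ and the $\nabla w_i$ are linearly independent. The identity
$$L_j^t(vw)=wL_j^tv-v\Delta w-(2\nabla v+b_jv)\cdot\nabla w$$
shows that $v_0w_i$ solves $L_1^t$.

Put $\vartheta=\mathcal Tv_0/v_0$. It equals $1$ for $|y|>1$, so it is positive near $e$. By (24), both $\vartheta v_0$ and $\vartheta v_0w_i$ solve $L_2^t$ near $e$. The same identity then gives
$$2\nabla\log\vartheta=b_1-b_2 .$$

Return to the original coordinates, where $c_1=c_2=0$. The last relation persists, since $b_1-b_2$ transforms as a one-form. The field $J_0=\nabla v_0+b_1v_0$ is divergence free, and so is
$$\nabla(\vartheta v_0)+b_2\vartheta v_0=\vartheta J_0-v_0\nabla\vartheta .$$
Thus $\operatorname{div}(v_0\nabla\vartheta)=J_0\cdot\nabla\vartheta$. Testing with $\phi/v_0$, $\phi\in C_c^\infty$, gives $L_1\vartheta=0$. Since $\vartheta=1$ on an open subset, unique continuation gives $\vartheta=1$ near $0$. Hence $b_1=b_2$ there. ∎

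## 5. Proof of Theorem 2

The Dirichlet problems below are uniquely solvable because $q_j\ge0$ [GT, Theorem 8.3].

**Boundary values of $a$.** Suppose $a_1>a_2$ at $x_0\in\Gamma$. Take a sequence of real data $g$ of unit $H^{1/2}$ norm whose supports shrink to $x_0$. They tend weakly to zero. The corresponding solutions $u_1,u_2$ are bounded in $H^1$ and tend to zero in $L^2$. By Caccioppoli's inequality they tend to zero in $H^1$ away from $x_0$.

After multiplication by a fixed cutoff, either solution is a lift of $g$ in either domain. Pair the common flux with $g$ using these lifts. With integrals over $\Omega_1\cap\mathcal C$, and up to $o(1)$,
$$\int a_1|\nabla u_1|^2=\int a_2|\nabla u_2|^2=\int a_2\nabla u_1\cdot\nabla u_2 .$$
Hence
$$0\le\int a_2|\nabla(u_1-u_2)|^2=\int(a_2-a_1)|\nabla u_1|^2+o(1).$$
This is impossible, because $\|\nabla u_1\|\ge c$ by the trace theorem. By symmetry, $a_1=a_2$ on $\Gamma$.

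**Green kernels.** Put $\Omega_j^e=\Omega_j\cup\mathcal C$ and $O_0=\mathcal C\setminus\overline{\Omega_j}$. Extend $a_j$ to $O_0$ constantly along vertical lines, and extend $B_j,q_j$ by zero. The extensions agree in $O_0$. Let $G_j^0$ be the Dirichlet inverse on $\Omega_j^e$ of
$$L_j^0=a_j^{-1}\mathcal A_j=-\Delta+\beta_j\cdot\nabla+q_j/a_j .$$

By (K), applied to the transpose, its kernel is a separate solution off the diagonal. For $p>n/2$ we have $|G_j^0f(x)|\le C\|f\|_{L^p}$, locally uniformly in $x$. So $G_j^0(x,\cdot)$ is bounded in $L^{p'}$, and interior estimates give (14). To get (15), expand $\langle L_j^0(\chi G_j^0f),v\rangle=0$ and let $f\to\delta_y$.

Let $f\in C_c^\infty(O_0)$. Keep $G_1^0f$ in $O_0$, and in $\Omega_2$ take the $\mathcal A_2$-solution with the same trace in $H^{1/2}_\Gamma$. The resulting function lies in $H^1_0(\Omega_2^e)$. Since the fluxes agree, it solves $L_2^0u=f$. Thus $G_1^0=G_2^0$ on $O_0\times O_0$.

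**Continuation.** Fix a nonzero $f_0\in C_c^\infty(O_0)$ with $f_0\ge0$, and put $u_j=G_j^0f_0$. These functions are $C^1$, and they are positive by the strong maximum principle. Define
$$L_j=u_j^{-1}L_j^0u_j=-\Delta+b_j\cdot\nabla+f_0/u_j,\qquad b_j=\beta_j-2\nabla\log u_j .$$
The zero-order terms agree and are supported in $O_0$. The Green kernels $G_j=u_j(x)^{-1}G_j^0(x,y)u_j(y)$ agree on $O_0\times O_0$.

Consider the open set of points of $\Omega_1^e\cap\Omega_2^e$ near which $b_1=b_2$ almost everywhere. Let $O$ be its component containing $O_0$. Removing a point does not disconnect $O$. So unique continuation, first in $x$ and then in $y$, gives $G_1=G_2$ on $O\times O$.

Suppose $O\ne\Omega_1^e$. Then some ball in $O$ has a boundary point $x_0\in\Omega_1^e\setminus O$.

- If $x_0\in\Omega_2^e$, shrink the ball and rescale. Proposition 6 gives $x_0\in O$, a contradiction.
- Otherwise $x_0\in\partial\Omega_2\setminus\overline{\mathcal C}$, and $u_2(x)\to0$ as $x\to x_0$ [GT, Theorem 8.27]. But $u_1(x_0)>0$, and on the ball $\nabla\log(u_2/u_1)=(\beta_2-\beta_1)/2$ is bounded. This is again a contradiction.

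Hence $O=\Omega_1^e$, and by symmetry $O=\Omega_2^e$. So $\Omega_1=\Omega_2$.

Put $\kappa=u_2/u_1$ and $\kappa'=a_1/(a_2\kappa)$. Both equal $1$ in $O_0$, and (2) holds. Since $\nabla\log\kappa$ is bounded, both are positive and Lipschitz on $\overline{\Omega_1}$. The equality $L_1=L_2$ says that
$$\kappa'\mathcal A_2(\kappa u)=\mathcal A_1u\quad\text{in }\Omega_1^e. \tag{25}$$
Take $u,v\in H^1_0(\Omega_1^e)$ in the weak form of (25). The contributions of $O_0$ cancel, and the restrictions of such functions are dense in $H^1_\Gamma$. This gives the first identity in (1). ∎

## 6. Proof of Theorem 1

**Separating the inputs.** This step follows [K, KLLY]. For $|\arg z|\le\pi-\delta$ and $|z|$ large,
$$\Big|\mathfrak a(u,\bar u)+z\int\rho|u|^2\Big|\ge c\big(\|\nabla u\|^2+|z|\|u\|^2\big).$$
Let $\Lambda(z)g$ be the flux of the solution of $(\mathcal A+z\rho)u=0$ with boundary value $g$. Let $S(z)\phi$ be the flux of the $H^1_0$ solution of $(\mathcal A+z\rho)u=\phi$.

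Choose $\theta\in(\pi/2,\pi)$ with $\alpha_j\theta<\pi$, and take $p_0$ large. For both models, $\Lambda(p^\alpha)$ and $S(p^\alpha)$ are holomorphic and polynomially bounded in the sector $\Xi=\{|\arg(p-p_0)|<\theta\}$.

The solution is defined by $(\mathcal A+p^\alpha\rho)\hat u=p^{\alpha-1}\rho u_0+\hat\sigma f$ and $\hat u|_{\partial\Omega}=\hat\Phi$. So its flux has Laplace transform
$$\Big[p^{\alpha-1}S(p^\alpha)(\rho u_0)+\hat\sigma(p)S(p^\alpha)f\Big]+\sum_{k\ge1}\widehat{\psi_k'}(p)\,p^{-1}\Lambda(p^\alpha)g_k. \tag{26}$$

By contour deformation, a polynomially bounded holomorphic function on $\Xi$ is the transform of a distribution that is supported in $t\ge0$ and analytic for $t>0$. The bracket therefore corresponds to a distribution analytic for $t>\max\operatorname{supp}\sigma$. The $k$-th term vanishes for $t<t_{2k-2}$ and is analytic for $t>t_{2k-1}$.

The data for $t<t_0$ thus determine the bracket. Inductively, the data for $t<t_{2k}$ determine the $k$-th term. Since $\psi_k'\not\equiv0$,
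$$\Lambda_1(p^{\alpha_1})=\Lambda_2(p^{\alpha_2})\quad\text{on }H^{1/2}_\Gamma .$$

**Domain, order and coefficients.** For large real $p$, apply Theorem 2 with the potentials $q_j+p^{\alpha_j}\rho_j$. We get $\Omega_1=\Omega_2$. By (2), the functions $\kappa,\kappa'$ do not depend on $p$. Hence
$$\mathfrak a_2(\kappa u,\kappa'v)-\mathfrak a_1(u,v)=\int\big(p^{\alpha_1}\rho_1-p^{\alpha_2}\kappa\kappa'\rho_2\big)uv$$
for all large $p$. This forces $\alpha_1=\alpha_2=:\alpha$ and the first two identities in (1).

**Sources.** Those identities give $S_1(z)\phi=S_2(z)(\phi/\kappa')$. Put $u_0=u_0^2-\kappa u_0^1$ and $f=f_2-f_1/\kappa'$. Equality of the brackets in (26) reads
$$p^{\alpha-1}S_2(p^\alpha)(\rho_2u_0)+\hat\sigma(p)S_2(p^\alpha)f=0,\qquad p\in\Xi. \tag{27}$$

Suppose $S_2(p^\alpha)f\not\equiv0$. Test (27) on a suitable boundary function and divide by a power of $p-p_0+1$. This exhibits the entire function $\hat\sigma$ as a quotient of bounded holomorphic functions in $\Xi$. By Nevanlinna's theorem [D, Chapter 2], $\log^+|\hat\sigma|$ has a harmonic majorant there.

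Fix $\theta'\in(\pi/2,\theta)$. Mapping $\Xi$ to a half-plane and using Harnack's inequality gives
$$\log|\hat\sigma(p)|\le C(1+|p|)^{\pi/(2\theta)}\qquad\text{for }|\arg(p-p_0)|\le\theta' .$$
The exponent is less than $1$. The complementary sector has opening less than $\pi$, and $\hat\sigma$ has exponential type. By Phragmén–Lindelöf, $e^{\delta p}\hat\sigma(p)$ is bounded in that sector for every $\delta>0$. So $\hat\sigma$ has exponential type zero. By Paley–Wiener, $\sigma$ is supported at $0$, so $\sigma=0$. This is a contradiction.

Both terms of (27) therefore vanish. Dropping the index $2$, it remains to show that $S(z)(\rho w)=0$ for all large $z$ implies $w=0$.

Fix a large $z_0$ and put $\mathcal K=(\mathcal A+z_0\rho)^{-1}\rho$. Equip $H^1_0$ with the product $\int a\nabla u\cdot\nabla\bar v$. On this space $\mathcal K=(I+\mathcal E)\mathcal K_0$, where $\mathcal E$ is compact and $I+\mathcal E$ is invertible. The operator $\mathcal K_0=(-\operatorname{div}a\nabla)^{-1}\rho$ is injective and self-adjoint, with eigenvalues $O(j^{-2/n})$. Keldysh's theorem [GK, Theorem V.8.1] says that under these conditions the root vectors of $\mathcal K^*=\mathcal K_0(I+\mathcal E^*)$ are complete.

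Put $\mathcal Fw=S(z_0)(\rho w)$. Then
$$S(z)(\rho w)=\mathcal F\big(I+(z-z_0)\mathcal K\big)^{-1}w,$$
so $\mathcal F\mathcal K^jw=0$ for all $j\ge0$. The resolvent set of $\mathcal K$ is connected. Hence $\mathcal F\mathcal K^j\Pi\mathcal Kw=0$ for every Riesz projection $\Pi$ at a nonzero eigenvalue.

If $\Pi\mathcal Kw\ne0$, the span of its iterates contains an eigenfunction with zero flux on $\Gamma$. Extending it by zero to $O_0$ contradicts unique continuation. So all $\Pi\mathcal Kw$ vanish, and completeness gives $\mathcal Kw=0$. Thus $w=0$. We conclude that $u_0=f=0$, which completes (1).

**Removing the gauge.** Put $w=\log(a_1/a_2)$. We have $\rho_1/a_1=\rho_2/a_2$, so $a_1=a_2$ is equivalent to $\rho_1=\rho_2$. By (2), and by (25) applied to $u=1$, the following hold in $\Omega_1^e$:
$$2\nabla\log\kappa=\nabla w+\frac{B_2}{a_2}-\frac{B_1}{a_1},\qquad -\Delta\kappa+\beta_2\cdot\nabla\kappa+\Big(\frac{q_2}{a_2}-\frac{q_1}{a_1}\Big)\kappa=0. \tag{28}$$
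In $O_0$ we have $\kappa=1$ and $w=0$. There are three cases.

- If $a_1=a_2$ and $B_1=B_2$, the first equation gives $\kappa=1$.
- If $a_1=a_2$ and $q_1=q_2$, unique continuation for $\kappa-1$ in the second equation gives $\kappa=1$.
- If $B_1=B_2$ and $q_1=q_2$, then $|\Delta\kappa|+|\nabla w|\le C(|\nabla\kappa|+|w|)$. For compactly supported $v$, integration by parts gives $\tau\|e^{\tau\varphi}v\|\le C\|e^{\tau\varphi}\nabla v\|$. Adding this to (3) gives a Carleman estimate for the pair $(\kappa-1,w)$ that absorbs the right side. So unique continuation holds for the pair, and $\kappa=1$, $w=0$.

In each case $\kappa=\kappa'=1$ and $a_1=a_2$. By (28) and (1), the remaining coefficients and the sources agree. ∎

## References

[CR] P. Caro, K. Rogers, *Global uniqueness for the Calderón problem with Lipschitz conductivities*, Forum Math. Pi 4 (2016).

[D] P. Duren, *Theory of $H^p$ Spaces*, Academic Press, 1970.

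[GK] I. Gohberg, M. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, AMS, 1969.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[H] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[IUY] O. Imanuvilov, G. Uhlmann, M. Yamamoto, *The Calderón problem with partial data in two dimensions*, J. Amer. Math. Soc. 23 (2010).

[J] J. Janno, *Uniqueness of simultaneous reconstruction of general space- and time-dependent sources and initial states in fractional diffusion equations and systems from single boundary measurements*, arXiv:2604.25266.

[K] Y. Kian, *Simultaneous determination of coefficients, internal sources and an obstacle of a diffusion equation from a single measurement*, arXiv:2007.08947.

[KKL] A. Katchalov, Y. Kurylev, M. Lassas, *Inverse Boundary Spectral Problems*, Chapman & Hall/CRC, 2001.

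[KLLY] Y. Kian, Z. Li, Y. Liu, M. Yamamoto, *Unique determination of several coefficients in a fractional diffusion(-wave) equation by a single measurement*, arXiv:1907.02430.

[KMO] Y. Kian, M. Morancey, L. Oksanen, *Application of the boundary control method to partial data Borg–Levinson inverse spectral problem*, arXiv:1703.08832.

[KU] K. Krupchyk, G. Uhlmann, *Uniqueness in an inverse boundary problem for a magnetic Schrödinger operator with a bounded magnetic potential*, Comm. Math. Phys. 327 (2014).

[L] M. Lassas, *Introduction to inverse problems for non-linear partial differential equations*, arXiv:2503.12448.

[LLO] T. Liimatainen, Y.-H. Lin, P. Ola, *A Schiffer-type inverse obstacle problem for the planar Schrödinger equation with a single measurement*, arXiv:2610.12206.

[O] OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint, September 2026, github.com/openai/math.

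[PSU] G. Paternain, M. Salo, G. Uhlmann, *Invariant distributions, Beurling transforms and tensor tomography in higher dimensions*, Math. Ann. 363 (2015).

[UW] G. Uhlmann, Y. Wang, *The partial data Calderón problem in dimension three*, arXiv:2606.10247.
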